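\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\CC}{CC}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}

\title{Multipliers on integer tilings and Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
Every tiling of the integers by translates of a finite set is periodic, and it is a long-standing problem how large the period can be in terms of the diameter $n$ of the tile. We prove the upper bound $\exp(n^{\Oh(1/\log\log n)})$. This improves Bir\'o's bound $\exp(n^{1/3+\epsilon})$ from 2005 and rules out growth of the form $\exp(n^c)$ with $c>0$. For tilings that satisfy the Coven--Meyerowitz condition (T2), which conjecturally means all tilings, we obtain the quasipolynomial bound $\exp((\log n)^{3+o(1)})$. The known lower bound is $\exp((\log n)^{2-o(1)})$.

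The proofs adapt the multiplier technique that Kluge applied to the Weisfeiler-Leman algorithm on circulant graphs. As a second application we prove the log-rank conjecture for Toeplitz matrices, and hence for circulant matrices: a Boolean Toeplitz matrix of rank $r$ has deterministic communication complexity $\Oh(\log^3 r)$.

\tableofcontents

\section{Introduction}

A finite set $A\subseteq\Z$ and a set $B\subseteq\Z$ form a \textbf{tiling}, written $A\oplus B=\Z$, if every integer has exactly one representation $a+b$ with $a\in A$ and $b\in B$. We call $A$ the \textbf{tile} and $\max A-\min A$ its \textbf{diameter}. The set $B$ is always periodic, and the \textbf{period} of the tiling is the least $N\geq1$ with $B+N=B$. Let $\D(n)$ be the largest period of a tiling whose tile has diameter at most $n$.

The problem of estimating $\D(n)$ goes back to Newman \cite{Newman}, whose pigeonhole argument gives $\D(n)\leq 2^n$. Ruzsa \cite{Ruzsa} and Kolountzakis \cite{Kol} lowered this to $\exp(n^{1/2+o(1)})$. Bir\'o \cite{Biro} then proved $\D(n)\leq\exp(n^{1/3+\epsilon})$ for every $\epsilon>0$ and large $n$, which is the best earlier bound that we know of. In the other direction, Steinberger \cite{Steinberger} constructed tilings showing that
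\begin{equation}\label{lower}
\D(n)\geq\exp\bigl(c\,(\log n)^2/\log\log n\bigr)
\end{equation}
for a constant $c>0$ and large $n$. These bounds leave open whether $\log\D(n)$ grows like a power of $n$.

Our approach comes from the work of Kluge \cite{Kluge} on circulant graphs. He uses the Frobenius congruence in the group ring to make the partitions computed by the Weisfeiler-Leman algorithm stable under \textbf{multipliers}, that is, under the maps $x\mapsto tx$ with $t$ coprime to the group order. After that, elements related by a multiplier behave alike, and each class of such elements accounts for only logarithmically many rounds. We carry this way of counting over to tilings. Here the multipliers are the integers coprime to $|A|$. They divide the tile into few classes, and each class turns out to account for a factor of at most $n$ in the period. This gives:

\begin{theorem}\label{main}
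We have $\D(n)\leq\exp\bigl(n^{\Oh(1/\log\log n)}\bigr)$. In particular, $\D(n)\leq\exp(n^\epsilon)$ for every $\epsilon>0$ and all large $n$.
\end{theorem}

More can be said under a standard condition on the tiling. For a finite set $C$ of non-negative integers put $C(X):=\sum_{c\in C}X^c$. Let $S_C$ be the set of prime powers $s>1$ for which the cyclotomic polynomial $\Phi_s$ divides $C(X)$. The set $C$ satisfies \textbf{(T2)} if $\Phi_{s_1\cdots s_k}$ divides $C(X)$ whenever $s_1,\dots,s_k\in S_C$ are powers of distinct primes. This condition was introduced by Coven and Meyerowitz \cite{CM}, and the conjecture named after them says that every tile satisfies it.

We say that a tiling $A\oplus B=\Z$ with period $N$ satisfies (T2) if $A-\min A$ and $B\cap[0,N)$ both do. Both sets are tiles, so the conjecture implies this for all tilings.

\begin{theorem}\label{main_T2}
For every $\epsilon>0$ there is a constant $C$ with the following property. If a tiling satisfies (T2), its tile $A$ has diameter at most $n$, and $|A|$ has $\omega\geq1$ distinct prime divisors, then the period is at most $(2n)^{C\omega^{2+\epsilon}}$.
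\end{theorem}

Since $2^\omega\leq|A|\leq n+1$, this can be combined with \eqref{lower}:

\begin{corollary}
If the Coven--Meyerowitz conjecture holds, then
$$(\log n)^{2-o(1)}\leq\log\D(n)\leq(\log n)^{3+o(1)}.$$
\end{corollary}

We do not determine the exact order of $\log\D(n)$. Theorem \ref{main} shows unconditionally that it is smaller than every power of $n$, but our proof of a polylogarithmic bound needs (T2).

The second part of the paper concerns another family of $0/1$-sequences with short linear recurrences. For a Boolean matrix $H$, let $\CC(H)$ be the number of bits that two players have to exchange in a deterministic protocol to compute $H(x,y)$, when one of them knows $x$ and the other knows $y$. The \textbf{log-rank conjecture} of Lov\'asz and Saks \cite{LS} says that $\CC(H)$ is bounded by a polynomial in $\log r$, where $r$ is the rank of $H$ over the reals. Sudakov and Tomon \cite{ST} proved $\CC(H)=\Oh(\sqrt r)$. Much effort has gone into the matrices $f(x+y)$ over the group $\Z_2^k$, see \cite{TWXZ,HHLO}.

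We settle the conjecture for cyclic groups, and more generally for \textbf{Toeplitz matrices}, the rectangular matrices whose entries depend only on $x-y$. In this part the multipliers act as Galois automorphisms, as they do in Kluge's analysis of color refinement.

\begin{theorem}\label{logrank}
Every Boolean Toeplitz matrix $H$ of rank $r\geq2$ satisfies $\CC(H)=\Oh(\log^3r)$.
\end{theorem}

The exponent $3$ cannot be replaced by a number below $2$, even for circulant matrices (Remark \ref{sharp}). If $H$ is the adjacency matrix of a graph, then vertices $x$ for which the inputs $(x,x)$ produce the same transcript form an independent set. Hence the graph version of the conjecture follows as well:

\begin{corollary}
A circulant graph whose adjacency matrix has rank $r\geq 2$ has chromatic number at most $2^{\Oh(\log^3r)}$.
\end{corollary}

\paragraph{Related work.}
The invariance of tilings under multipliers (Lemma \ref{dilation}) is due to Tijdeman \cite{Tijdeman}. It rests on the same congruence as Schur's theorem on multipliers, and our use of it in Proposition \ref{coprime_part} is close to the divisor criterion of Sands \cite{Sands}. Greenfeld and Tao \cite{GT} used this invariance to obtain periods polynomial in $n$ when $|A|$ is fixed. {\L}aba and Zakharov \cite{LZ} proved the bound $\exp(\Oh((\log n)^2/\log\log n))$ for those tilings whose period has the same prime divisors as $|A|$, and Lemma \ref{smooth_part} is their argument. Our contribution is the control of the remaining primes. The complements in Lemma \ref{standard} come from \cite{CM}, and alternating sums over cuboids are a standard tool for tilings, see \cite{LL}. Lemma \ref{tree} adapts the decision tree of Midrij\=anis \cite{Mid} to larger alphabets.

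\paragraph{Organization of the paper.}
Section \ref{sec2} contains the two forms of multiplier invariance that we need. We prove Theorem \ref{main} in Section \ref{sec3.2} and Theorem \ref{main_T2} in Section \ref{sec3.3}. Section \ref{sec4} is independent of Section \ref{sec3} and proves Theorem \ref{logrank}.

\section{Spectra and multipliers}\label{sec2}

We write $1_B$ for the indicator function of a set $B$, and $p^k\,\|\,N$ if $p^k$ is the largest power of the prime $p$ that divides $N$. Logarithms are natural unless a base is given.

\begin{definition}
A periodic function $f:\Z\to\Q$ has a unique expansion $f(x)=\sum_\zeta c_\zeta\zeta^x$ as a finite sum over roots of unity. Its \textbf{spectrum} is $\Spec(f):=\{\zeta\mid c_\zeta\neq0\}$.
\end{definition}

By uniqueness, the least period of $f$ is the least common multiple of the orders of the elements of $\Spec(f)$. Our functions will be periodic for the following reason:

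\begin{lemma}\label{periodic}
Let $f:\Z\to\{0,1\}$ and let $u(X)=\sum_ju_jX^j$ be a non-zero Laurent polynomial such that $\sum_ju_jf(x+j)=\gamma$ for all $x\in\Z$. Then $f$ is periodic and every $\zeta\in\Spec(f)\setminus\{1\}$ is a root of $u$. If $\gamma=0$, then every $\zeta\in\Spec(f)$ is a root of $u$.
\end{lemma}
\begin{proof}
Let $k$ be the difference between the largest and the smallest exponent in $u$. Any $k$ consecutive values of $f$ determine all values in both directions. Two blocks of $k$ consecutive values must coincide, so $f$ is periodic. The other claims follow by comparing coefficients in $\sum_\zeta c_\zeta u(\zeta)\zeta^x=\gamma$.
\end{proof}

The first form of invariance comes from the Galois group:

\begin{lemma}\label{galois}
Let $f:\Z\to\Q$ be periodic. If $\Spec(f)$ contains one root of unity of order $d$, then it contains all $\varphi(d)$ of them.
\end{lemma}
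\begin{proof}
If $N$ is a period, then $c_\zeta=\frac1N\sum_{x=0}^{N-1}f(x)\zeta^{-x}$. For $t$ coprime to $N$, the automorphism of the $N$-th cyclotomic field that raises all $N$-th roots of unity to the power $t$ maps $c_\zeta$ to $c_{\zeta^t}$.
\end{proof}

Now let $A\oplus B=\Z$ with $\min A=0$. Then $\sum_{a\in A}1_B(x-a)=1$ for all $x$, so Lemma \ref{periodic} shows that $B$ has a period $N$. With $B_0:=B\cap[0,N)$ and $U_N(X):=1+X+\dots+X^{N-1}$, the tiling property is equivalent to
\begin{equation}\label{tiling}
A(X)B_0(X)\equiv U_N(X)\pmod{X^N-1}.
\end{equation}
In particular $|A||B_0|=N$. The second form of invariance comes from the Frobenius congruence, and it also covers multipliers that are not coprime to $N$:

\begin{lemma}[Tijdeman]\label{dilation}
If $t\geq1$ is coprime to $|A|$, then $tA\oplus B=\Z$. Consequently $A(\zeta^t)=0$ for all $\zeta\in\Spec(1_B)\setminus\{1\}$.
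\end{lemma}
\begin{proof}
By induction on the number of prime factors we may assume that $t$ is prime. We compute in $\Z[X]/(X^N-1)$, where $A(X)U_N(X)=|A|U_N(X)$. Modulo $t$ we have
$$A(X^t)B_0(X)\equiv A(X)^tB_0(X)=|A|^{t-1}U_N(X)\equiv U_N(X).$$
Thus the $N$ coefficients of $A(X^t)B_0(X)$ are non-negative integers congruent to $1$ modulo $t$. Their sum is $N$, so they all equal $1$, and $tA\oplus B=\Z$. Lemma \ref{periodic} applied to this tiling gives $A(\zeta^{-t})=0$, and complex conjugation gives $A(\zeta^t)=0$.
\end{proof}

\section{Periods of tilings}\label{sec3}

\subsection{General constructions}

Throughout this section we fix a tiling $A\oplus B=\Z$ with $0\in A\subseteq[0,n]$ and period $N$. We assume $|A|\geq2$, since otherwise $N=1$. Let $P$ be the set of primes dividing $|A|$ and let $\omega:=|P|$.

\begin{definition}
The \textbf{$P$-part} of a positive integer is its largest divisor with all prime factors in $P$. We write $N=MQ$, where $M$ is the $P$-part of $N$.
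\end{definition}

Thus $Q$ is coprime to $|A|$. As $|A|$ divides $N$, the prime divisors of $M$ are exactly the elements of $P$. So an integer is a multiplier in the sense of Lemma \ref{dilation} as soon as it is positive and a unit modulo $M$. Its residue modulo $Q$ is unrestricted, and we will use this freedom twice.

The factor $M$ is easy to bound:

\begin{lemma}\label{smooth_part}
We have $M\leq(2n)^\omega$.
\end{lemma}
\begin{proof}
Let $p^k\,\|\,M$ with $k\geq1$. Some $\zeta\in\Spec(1_B)$ has an order $d$ divisible by $p^k$. It is a root of $A(X)$, which has degree at most $n$. Hence $p^k\leq2\varphi(p^k)\leq2\varphi(d)\leq2n$.
\end{proof}

It remains to bound $Q$. Both of our arguments start from the same observation. If $q$ is a prime divisor of $Q$, then $N/q$ is not a period, so there are elements of $B$ that leave $B$ when shifted by $N/q$, and likewise by $-N/q$.

\subsection{Counting multiplier classes}\label{sec3.2}

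Two positive integers $a,a'$ have the same $P$-part if and only if $ta=t'a'$ for some multipliers $t,t'$. We show that a single element from each of these classes is enough to control $Q$:

\begin{proposition}\label{coprime_part}
Let $R\subseteq A\setminus\{0\}$ contain one element for each $P$-part that occurs in $A\setminus\{0\}$. Then $Q$ divides $\lcm(R)$.
\end{proposition}
\begin{proof}
Let $q^k\,\|\,Q$ with $k\geq1$, and choose $b\in B$ with $b+N/q\notin B$. By Lemma \ref{dilation} we have $QA\oplus B=\Z$. Hence
$$b+N/q=b'+Qa$$
for some $b'\in B$ and $a\in A$, and $a\neq0$ by the choice of $b$. Let $a^*\in R$ have the same $P$-part as $a$. We claim that $q^k$ divides $a^*$, which proves the proposition.

Suppose that it does not. We are going to find a multiplier $t$ with
\begin{equation}\label{congruence}
ta^*\equiv Qa-N/q\pmod N.
\end{equation}
It suffices to solve this modulo each of the pairwise coprime numbers $M$, $q^k$ and $Q/q^k$.
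\begin{itemize}
\item Modulo $M$ the right side is $Qa$. Write $a=m\alpha$ and $a^*=m\alpha^*$, where $m$ is the common $P$-part. Then $Q$, $\alpha$ and $\alpha^*$ are units modulo $M$, so the unit $t\equiv Q\alpha(\alpha^*)^{-1}$ is a solution.
\item Modulo $q^k$ the right side is $-N/q$, which is divisible by $q^{k-1}$. By assumption $\gcd(a^*,q^k)$ divides $q^{k-1}$, so there is a solution.
\item Modulo $Q/q^k$ the right side is $0$, so $t\equiv0$ is a solution.
\end{itemize}
The Chinese remainder theorem gives a positive solution $t$ of \eqref{congruence} that is a unit modulo $M$. Therefore $tA\oplus B=\Z$.

On the other hand, \eqref{congruence} says that $b-ta^*\equiv b'\pmod N$, so $b-ta^*\in B$. Then $b=0+b=ta^*+(b-ta^*)$ has two different representations in $tA+B$, a contradiction.
\end{proof}

The number of classes is small because $|A|$ has few prime divisors:

\begin{lemma}\label{count}
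For large $n$ we have $\omega=\Oh(\log n/\log\log n)$, and at most $n^{\Oh(1/\log\log n)}$ positive integers up to $n$ have all their prime factors in $P$.
\end{lemma}
\begin{proof}
The first claim follows from $\omega!\leq|A|\leq n+1$. For the second we use Rankin's method with $\sigma:=1/\log\log n$. The number in question is at most
$$n^\sigma\prod_{p\in P}(1-p^{-\sigma})^{-1}.$$
If $p\geq\sqrt{\log n}$, then $p^{-\sigma}\leq e^{-1/2}$ and the corresponding factor is at most $3$. There are at most $\sqrt{\log n}$ other factors, and each of them is at most $(1-2^{-\sigma})^{-1}=\Oh(\log\log n)$. So the logarithm of our bound is at most
$$\frac{\log n}{\log\log n}+\omega\log3+\Oh\bigl(\sqrt{\log n}\,\log\log\log n\bigr)=\Oh\Bigl(\frac{\log n}{\log\log n}\Bigr).\qedhere$$
\end{proof}

\begin{proof}[Proof (Theorem \ref{main})]
Lemma \ref{smooth_part} and Proposition \ref{coprime_part} give $N=MQ\leq(2n)^\omega n^{|R|}$. The elements of $R$ have distinct $P$-parts, each at most $n$. Hence Lemma \ref{count} yields
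$$\log N\leq(\omega+|R|)\log(2n)\leq n^{\Oh(1/\log\log n)}.\qedhere$$
\end{proof}

\subsection{Tilings with the property (T2)}\label{sec3.3}

In this section we assume that $A$ and $B_0=B\cap[0,N)$ satisfy (T2). The plan is to replace the set $R$ by a weighted family of differences of $A$. The total weight will be small, but every prime power in $Q$ will divide a substantial share of these differences.

We begin with the known consequences of (T2). By \eqref{tiling}, each prime power $s>1$ dividing $N$ lies in $S_A$ or in $S_{B_0}$. If $s$ is a power of $p$, then $\Phi_s(1)=p$. Moreover, $\prod_{s\in S_C}\Phi_s(1)$ divides $C(1)=|C|$ for every non-empty finite set $C$. Therefore
$$N\leq\prod_{s\in S_A}\Phi_s(1)\prod_{s\in S_{B_0}}\Phi_s(1)\leq|A||B_0|=N.$$
So $S_A$ and $S_{B_0}$ partition the prime powers dividing $N$, and the two products equal $|A|$ and $|B_0|$ respectively.

\begin{definition}
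Put $L:=\lcm(S_A)$. This is a divisor of $M$ whose set of prime divisors is $P$. For $p\in P$ let $p^{\ell_p}\,\|\,L$ and $p^{n_p}\,\|\,N$, and put $h_p:=p^{\ell_p-1}N/p^{n_p}$.
\end{definition}

\begin{lemma}\label{standard}
The elements of $A$ are pairwise distinct modulo $L$. For every $x\in\Z$ there is at most one tuple $(j_p)_{p\in P}$ with $0\leq j_p<p$ and $x-\sum_pj_ph_p\in B$.
\end{lemma}
\begin{proof}
Let $(C,K)$ be one of the pairs $(A,L)$ and $(B_0,N)$. For a prime power $s>1$ dividing $K$, let $K_s$ be the largest divisor of $K$ coprime to $s$. Define
$$C^*(X):=\prod_{s\mid K,\ s\notin S_C}\Phi_s(X^{K_s}),$$
where $s$ runs over prime powers. Every factor has non-negative coefficients and constant term $1$.

Let $\zeta$ have order $d>1$ with $d\mid K$. If all maximal prime power divisors of $d$ lie in $S_C$, then $C(\zeta)=0$ by (T2). Otherwise one of them, say $s$, lies outside $S_C$. Then $\zeta^{K_s}$ has order $s$ and $C^*(\zeta)=0$. Since also $C(1)C^*(1)=K$, we obtain
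$$C(X)C^*(X)\equiv U_K(X)\pmod{X^K-1}.$$
Dropping factors of $C^*$ can only decrease the coefficients of the left side, reduced modulo $X^K-1$. For $C=A$ we drop all factors and get the first claim. For $C=B_0$ we keep the factors with $s=p^{\ell_p}$ for $p\in P$. These are the polynomials $\sum_{j=0}^{p-1}X^{jh_p}$, which gives the second claim.
\end{proof}

Next we show that each prime power in $Q$ appears in the spectrum together with the whole of $L$:

\begin{lemma}\label{large_order}
Let $q^k\,\|\,Q$ with $k\geq1$. Then $\Spec(1_B)$ contains a root of unity whose order is divisible by $Lq^k$.
\end{lemma}
\begin{proof}
For a tuple $i=(i_p)_{p\in P}$ with $1\leq i_p<p$ consider the alternating sum
$$F_i(x):=\sum_{I\subseteq P}(-1)^{|I|}\,1_B\Bigl(x-\sum_{p\in I}i_ph_p\Bigr).$$
Choose $b\in B$ with $x_0:=b-N/q\notin B$. By Lemma \ref{standard} only $I=\emptyset$ contributes to $F_i(b)$, so $F_i(b)=1$ for all $i$.

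By the same lemma there is at most one tuple $j$ with $x_0-\sum_pj_ph_p\in B$, and it is not the zero tuple. We distinguish three cases.
\begin{itemize}
\item If there is no such $j$, then $F_i(x_0)=0$ for all $i$.
\item If $j_p\neq0$ for an odd prime $p$, then we can choose $i_p\neq j_p$, and again $F_i(x_0)=0$.
\item Otherwise $j_2=1$ and all other entries of $j$ vanish. Then $F_i(x_0)=-1$ for all $i$.
\end{itemize}
In each case $F_i(b)\neq F_i(b-N/q)$ for some $i$. Writing $1_B(x)=\sum_\zeta c_\zeta\zeta^x$, this means
$$\sum_\zeta c_\zeta\zeta^b\,(1-\zeta^{-N/q})\prod_{p\in P}(1-\zeta^{-i_ph_p})\neq0.$$
Hence some $\zeta\in\Spec(1_B)$ satisfies $\zeta^{N/q}\neq1$ and $\zeta^{h_p}\neq1$ for all $p\in P$. Its order divides $N$ but not $N/q$, so it is divisible by $q^k$. It does not divide $h_p$, so it is divisible by $p^{\ell_p}$.
\end{proof}

The multipliers turn this single root of unity into many vanishing sums:

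\begin{corollary}\label{vanishing}
Let $q^k\,\|\,Q$ with $k\geq1$. There is a $d$ with $L\mid d\mid M$ such that $\sum_{a\in Y}\eta^a=0$ for every root of unity $\eta$ of order $d$ and every intersection $Y$ of $A$ with a residue class modulo $q^k$.
\end{corollary}
\begin{proof}
Take $\zeta$ from Lemma \ref{large_order} and write its order as $dv$ with $d\mid M$ and $v\mid Q$. Then $L\mid d$ and $q^k\mid v$. A multiplier $t$ can be any unit modulo $M$ and any residue modulo $Q$. So the powers $\zeta^t$ include all products $\eta\theta$, where $\eta$ has order $d$ and $\theta^{q^k}=1$. Lemma \ref{dilation} gives $A(\eta\theta)=0$ for all of them. Averaging $\theta^{-z}A(\eta\theta)$ over $\theta$ leaves exactly the terms $\eta^a$ with $a\equiv z\pmod{q^k}$.
\end{proof}

We now show that a vanishing sum contains many pairs of terms whose quotient has its order in a short list. For this we use the lower bound of the linear sieve \cite[Chapters 11 and 12]{FI} in the following form:

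\textit{For every $\delta>0$ there are $c>0$ and $z_0$ such that the following holds for all $z\geq z_0$ and all sets $P'$ of primes below $z$. There are weights $\lambda_e\in\{0,\pm1\}$, indexed by the divisors $e$ of $\prod_{p\in P'}p$ and vanishing for $e\geq z^{2+\delta}$, such that}
\begin{equation}\label{sieve}
\sum_{e\mid m}\lambda_e\leq\begin{cases}1&m=1\\0&m>1\end{cases}
\end{equation}
\textit{for all divisors $m$ of $\prod_{p\in P'}p$, and $\sum_e\lambda_e/e\geq c\prod_{p\in P'}(1-1/p)$.}

\begin{lemma}\label{close_pairs}
For every $\epsilon>0$ there is a constant $C_0$, depending only on $\epsilon$, and a set $E$ of at most $C_0\omega^{2+\epsilon}$ divisors of $\prod_{p\in P}p$ with the following property. Let $d$ have $P$ as its set of prime divisors. Let $Y\subseteq\Z$ be finite with $\sum_{a\in Y}\eta^a=0$ for all $\eta$ of order $d$, and let $\pi_e$ be the number of ordered pairs $a\neq a'$ in $Y$ with $a\equiv a'\pmod{d/e}$. Then
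$$\sum_{e\in E}\frac{\pi_e}{e}\geq\frac{|Y|}{C_0\log(2\omega)}.$$
\end{lemma}
\begin{proof}
Choose $\delta>0$ with $(1+\delta)(2+\delta)\leq2+\epsilon$, and put $z:=C_1\omega^{1+\delta}$ for a large constant $C_1$. Take the sieve weights for $P':=\{p\in P\mid p<z\}$. Extend them by $\lambda_p:=-1$ for $p\in P\setminus P'$, and by $0$ on all remaining divisors of $\prod_{p\in P}p$. Then \eqref{sieve} holds for every divisor $m$ of $\prod_{p\in P}p$.

Let $E:=\{e\mid\lambda_e\neq0\}$, so that $|E|\leq z^{2+\delta}+\omega$. By Mertens' theorem there is a constant $c'>0$, depending only on $\delta$, with
$$\sum_e\frac{\lambda_e}{e}\geq\frac{c'}{\log z}-\frac{\omega}{z}\geq\frac{c'}{2\log z},$$
where the last inequality holds if $C_1$ is large enough.

For a $d$-th root of unity $\eta$ put $Y(\eta):=\sum_{a\in Y}\eta^a$, and let $m(\eta)$ be the product of all $p\in P$ with $\eta^{d/p}=1$. Then $m(\eta)=1$ if and only if $\eta$ has order $d$. Also, $e\in E$ divides $m(\eta)$ if and only if $\eta^{d/e}=1$. Using \eqref{sieve} and then orthogonality of characters we get
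$$0=\sum_{m(\eta)=1}|Y(\eta)|^2\geq\sum_{e\in E}\lambda_e\sum_{\eta^{d/e}=1}|Y(\eta)|^2=\sum_{e\in E}\lambda_e\,\frac de\,(|Y|+\pi_e).$$
As $\lambda_e\geq-1$, this implies $\sum_{e\in E}\pi_e/e\geq|Y|\sum_e\lambda_e/e\geq c'|Y|/(2\log z)$. Both required bounds now hold for a suitable $C_0$.
\end{proof}

\begin{proof}[Proof (Theorem \ref{main_T2})]
Take $E$ from Lemma \ref{close_pairs}. For $e\in E$ let $\Pi_e$ be the set of ordered pairs $a\neq a'$ in $A$ with $a\equiv a'\pmod{L/e}$. The elements of $A$ are distinct modulo $L$ by Lemma \ref{standard}, so $|\Pi_e|\leq e|A|$.

Let $q^k\,\|\,Q$ with $k\geq1$, and take $d$ from Corollary \ref{vanishing}. We apply Lemma \ref{close_pairs} to each residue class of $A$ modulo $q^k$ and add the results. Although $d$ depends on $q$, the number $L/e$ always divides $d/e$. Hence every pair counted by $\pi_e$ lies in $\Pi_e$, and we obtain
$$\sum_{e\in E}\frac1e\,\bigl|\{(a,a')\in\Pi_e\mid q^k\text{ divides }a-a'\}\bigr|\geq\frac{|A|}{C_0\log(2\omega)}.$$
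Multiply this by $\log q^k$ and sum over all prime divisors $q$ of $Q$. For a fixed pair $(a,a')$, the numbers $q^k$ that divide $a-a'$ have product at most $n$. Therefore
$$\frac{|A|\log Q}{C_0\log(2\omega)}\leq\sum_{e\in E}\frac{|\Pi_e|}{e}\log n\leq C_0\omega^{2+\epsilon}|A|\log n.$$
Together with Lemma \ref{smooth_part} this gives $\log N=\Oh(\omega^{2+2\epsilon}\log(2n))$, with a constant depending only on $\epsilon$. As $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{Communication with Toeplitz matrices}\label{sec4}

\subsection{General constructions}

Reversing the order of the columns turns a Toeplitz matrix into a Hankel matrix. We may therefore assume that $H(x,y)=h(x+y)$ for $0\leq x<m_1$ and $0\leq y<m_2$. Here $h$ is a Boolean function on $\{0,\dots,\ell\}$ with $\ell:=m_1+m_2-2$.

It is classical that low rank forces a linear recurrence on $h$. Because $h$ is Boolean, it even forces periodicity away from both ends:

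\begin{lemma}\label{hankel}
Let $H$ have rank $r\geq1$ and let $m_1,m_2>r^2+4r$. Then there is a periodic $f:\Z\to\{0,1\}$ with $|\Spec(f)|\leq r$ and $f(i)=h(i)$ for $r\leq i\leq\ell-2r$.
\end{lemma}
\begin{proof}
The first $r+1$ rows of $H$ are linearly dependent. So there are $u_0,\dots,u_r\in\Q$, not all zero, such that $g(i):=\sum_{j=0}^ru_jh(i+j)$ vanishes for $0\leq i<m_2$.

Consider the matrix with entries $g(x+y)$ for $0\leq x<m_1-r$ and $0\leq y<m_2$. Its rows are linear combinations of rows of $H$, so its rank is at most $r$. Suppose that $g(i_0)\neq0$ for some $i_0\leq\ell-2r$, and take $i_0$ minimal. Then the rows $x=i_0-m_2+1+\alpha$ and the columns $y=m_2-1-\beta$ exist for $0\leq\alpha,\beta\leq r$. They form the triangular matrix $(g(i_0+\alpha-\beta))$ of rank $r+1$, which is impossible. Hence $g(i)=0$ for all $0\leq i\leq\ell-2r$.

Let $j_0$ and $j_1$ be the smallest and the largest index with $u_j\neq0$. The values $h(j_0),\dots,h(\ell-2r+j_1)$ extend to a function $f:\Z\to\Q$ with $\sum_ju_jf(x+j)=0$ for all $x\in\Z$. In particular, $f$ agrees with $h$ on the required range.

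The solutions of this recurrence form a translation-invariant space of dimension $j_1-j_0\leq r$. So the translates of $w:=f^2-f$ span a space of dimension at most $s:=r^2+r$. Moreover, $w$ vanishes at $\ell-3r+1\geq s$ consecutive integers. If $w$ were non-zero, it would have a non-zero value next to a run of $s$ zeros. The same triangular pattern as above would then give $s+1$ linearly independent translates. Thus $w=0$ and $f$ is Boolean. By Lemma \ref{periodic} it is periodic, and its spectrum consists of roots of $\sum_ju_jX^j$.
\end{proof}

For the periodic case we need a decision tree. We use the theorem of Nisan and Szegedy \cite{NS} that a Boolean function on $\{0,1\}^t$, given by a polynomial of degree at most $k$, has at most $2k^2$ sensitive coordinates at any input.

\begin{lemma}\label{tree}
Let $F$ be a Boolean function of finitely many variables, each ranging over a finite set. Suppose that $F=\sum_iF_i$, where each $F_i$ is complex-valued and depends only on a set $V_i$ of at most $k$ variables. Then $F$ can be evaluated in at most $2k^2$ adaptive rounds, each of which reads the variables of one set $V_i$.
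\end{lemma}
\begin{proof}
Fix a reference value for each variable. By a monomial we mean a product of indicator functions of conditions $z_v=c$, where the variables $z_v$ are distinct and $c$ is not the reference value of $z_v$. The monomials form a basis of the space of all functions.

Let $z$ be the input, and let $F'$ be the restriction of $F$ to the values read so far. If $F'$ is constant, we stop. Otherwise we choose a monomial of $F'$ with non-zero coefficient whose set $U$ of variables is maximal under inclusion. This set is non-empty and contained in some $V_i$, and we read $V_i$.

By maximality, the coefficient of the chosen monomial does not change when all variables outside $U$ are set to their values in $z$. The resulting function is therefore not constant. So the value $F(z)$ can be changed by modifying $z$ only inside $U$.

Suppose that there are $t$ rounds. Their sets $U_1,\dots,U_t$ are pairwise disjoint. For $\xi\in\{0,1\}^t$ let $G(\xi)$ be the value of $F$ after performing the modification inside $U_j$ for all $j$ with $\xi_j=1$. Each $F_i$ depends on at most $k$ of the $\xi_j$, so $G$ has degree at most $k$. All $t$ coordinates of $G$ are sensitive at $0$, and hence $t\leq2k^2$.
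\end{proof}

\subsection{The protocol}

The connection between rank and degree is provided by Lemma \ref{galois}: a small spectrum can only contain roots of unity of small order.

\begin{proposition}\label{cyclic}
Let $f:\Z\to\{0,1\}$ be periodic with $|\Spec(f)|\leq r$, where $r\geq2$. Two players who know $x$ and $y$ respectively can compute $f(x+y)$ with $\Oh(\log^3r)$ bits of communication.
\end{proposition}
\begin{proof}
Group the terms in the expansion of $f$ by the order of the root of unity. This gives $f=\sum_df_d$, where $f_d(z)$ depends only on $z$ modulo $d$. By Lemma \ref{galois}, every order $d$ that occurs satisfies $\varphi(d)\leq r$. Since $\varphi(d)\geq\sqrt{d/2}$, we get $d\leq2r^2$.

Let $N$ be the least period of $f$. For every $p^m\,\|\,N$ we take the $m$ digits of $z\bmod p^m$ in base $p$ as variables. By the Chinese remainder theorem, this identifies $\Z_N$ with a product of finite sets. Knowing $z$ modulo a divisor $d$ of $N$ is the same as knowing a certain set $V_d$ of these variables, and $|V_d|\leq\log_2d$.

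Hence Lemma \ref{tree} applies with $k=\log_2(2r^2)$. The players follow its decision tree on the input $z=x+y$. To read $V_d$ they exchange $x\bmod d$ and $y\bmod d$, which costs $\Oh(\log r)$ bits. There are $\Oh(\log^2r)$ rounds.
\end{proof}

\begin{proof}[Proof (Theorem \ref{logrank})]
If $\min(m_1,m_2)\leq r^2+4r$, then one player can send the whole input with $\Oh(\log r)$ bits.

Otherwise the first player sends $\min(x,r)$ and $\min(m_1-1-x,2r)$, and the second player sends $\min(y,r)$ and $\min(m_2-1-y,2r)$. This costs $\Oh(\log r)$ bits. It reveals whether $x+y<r$ or $x+y>\ell-2r$, and in both cases it reveals $x+y$ itself. In the remaining case $H(x,y)=f(x+y)$ for the function $f$ of Lemma \ref{hankel}, and the players apply Proposition \ref{cyclic}.
\end{proof}

\begin{remark}\label{sharp}
There are circulant matrices of arbitrarily large rank $r$ with $\CC(H)\geq(\log r)^{2-o(1)}$.

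G\"o\"os, Pitassi and Watson \cite{GPW} construct Boolean functions $F$ of $m=k^{\Oh(1)}$ bits with degree at most $k^{1+o(1)}$ and decision tree depth at least $k^{2-o(1)}$. Let $g$ be the inner product modulo $2$ on $b$ bits. By \cite{CKLM}, for a suitable $b=\Oh(\log m)$ the function $F(g(x_1,y_1),\dots,g(x_m,y_m))$ needs at least $k^{2-o(1)}$ bits of communication.

Choose distinct primes $p_1,\dots,p_m$ between $4^b$ and $m^{\Oh(1)}$. Choose Boolean functions $g_i$ of period $p_i$ with $g_i(x+2^by)=g(x,y)$ for $0\leq x,y<2^b$, and put $f(z):=F(g_1(z),\dots,g_m(z))$. By the Chinese remainder theorem, the circulant matrix $(f(x-y))$ of order $p_1\cdots p_m$ contains the composed function as a submatrix, up to the order of rows and columns. On the other hand, $f$ is a sum of $m^{\Oh(\deg F)}$ functions, each of period $m^{\Oh(\deg F)}$. So the rank $r$ of this matrix satisfies $\log r\leq k^{1+o(1)}$.
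\end{remark}

\end{document}
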